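\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincoro}[main]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\Lg}{\mathfrak{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\PSupp}{PSupp}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
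\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}

\title[Frobenius elements in unramified extensions]{On the Order of Frobenius Elements in Maximal Unramified Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit number fields $K$ such that every Frobenius element has infinite order in the Galois group of the maximal unramified extension of $K$. Ihara's set of almost completely split primes is then empty, and all the Tsfasman--Vl\u adu\c t invariants of this extension can be computed: exactly one is non-zero. We also classify the finite supports of totally imaginary asymptotically good Galois number fields, and we give examples with an explicit infinite and co-infinite prime support. The proofs are unconditional. They use Hilbert modular forms modulo $p$ over the layers of a class field tower.
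\end{abstract}

\maketitle

\section{Introduction}

Ihara \cite{Ih} asked how many primes can have finite residue degree in an infinite unramified Galois extension of a number field, and he bounded a weighted count of them. Tsfasman and Vl\u adu\c t \cite{TV} turned his weights into invariants of arbitrary infinite global fields. Our purpose is to determine this set of primes exactly for several classes of extensions, including the maximal unramified extensions of some explicit number fields.

\subsection{} We use the notation of \cite{L1}. For a number field $K$, let $n_K$ be its degree, $g_K=\frac12\log|D_K|$ its genus, $\rd_K=|D_K|^{1/n_K}$ its root discriminant and $K^\ur$ its maximal everywhere unramified extension. Let $\Phi_q(K)$ count the places of norm $q$ if $q$ is a prime power, and the real or the complex places if $q=\R$ or $\C$. An infinite number field $\KK$ is the union of a tower $\{K_i\}$, and the limits
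$$\phi_q(\KK)=\lim_i\frac{\Phi_q(K_i)}{g_{K_i}},\qquad \phi_\infty(\KK)=\lim_i\frac{n_{K_i}}{g_{K_i}}$$
do not depend on the tower \cite{TV}. The support $\Supp(\KK)$ is the set of prime powers and symbols $q=\R,\C$ with $\phi_q>0$. The prime support $\PSupp(\KK)$ is the set of prime numbers having a power in $\Supp(\KK)$. The field $\KK$ is asymptotically good if $\phi_\infty>0$, that is, if $\rd_{K_i}$ is bounded.

\subsection{} Let $\KK/K$ be infinite, unramified and Galois, and let $f(v)$ be the order of the Frobenius at $v$. Ihara proved that
$$\sum_{f(v)<\infty}\frac{\log \N v}{\N v^{f(v)}-1}<\infty.$$
This leaves room for infinitely many places with $f(v)<\infty$. Hajir, Maire and Ramakrishna \cite{HMR} showed that infinitely many places can indeed split completely and, following Wilson \cite{Wil}, that all the $f(v)$ can be finite. They obtain these extensions by adding relations to a Golod--Shafarevich group.

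Adding relations cannot show that a Frobenius element has infinite order, and less is known in that direction. Using work of Labute and Schmidt, Lebacque \cite{L1,L2} constructed asymptotically good fields whose prime support avoids any given finite set, at the cost of ramification which grows with the set. He points out in \cite{L2} that neither the cohomological nor the analytic methods decide what happens at the remaining primes. In \cite{L1} he notes that no asymptotically good number field has a known support, and he asks whether there is one with a single non-zero invariant. To our knowledge, no number field with $K^\ur/K$ infinite was known to have only finitely many places with $f(v)<\infty$. Our main result is the following.

\begin{main}\label{thA}
Let $d$ be a squarefree integer with at least twelve prime factors greater than $3$, and let $K$ be a number field containing
$$\Q\big(\zeta_{24},\sqrt[3]{2},\sqrt[3]{3},\sqrt d\,\big).$$
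Then every Frobenius element of $\Gal(K^\ur/K)$ has infinite order.
\end{main}

Thus all the residue fields of $K^\ur$ are infinite. For a function field this property comes from the constant field extensions. Their usual substitutes over $\Q$, the cyclotomic towers, have unbounded root discriminant.

\begin{maincoro}\label{corB}
For $K$ as in Theorem \ref{thA}, we have $\phi_\C(K^\ur)=1/\log\rd_K$, while $\phi_\R(K^\ur)=0$ and $\phi_q(K^\ur)=0$ for every prime power $q$. If $K^\ur$ is the union of a tower of fields $K_i$ which are Galois over $\Q$, their class numbers and regulators satisfy
$$\lim_i\frac{\log(h_{K_i}R_{K_i})}{g_{K_i}}=1-\frac{\log 2\pi}{\log \rd_K}.$$
\end{maincoro}

\subsection{} Much smaller fields will do if we leave out one prime number. For a prime $p$, let $\Omega_p$ be the finite Galois extension of $\Q_p$ generated by all the $p$-th roots of all the elements of $\Q_p$.

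\begin{main}\label{thC}
Let $K$ be a totally imaginary number field and $p$ a prime number. Assume that
\begin{enumerate}
\item $K_v\Omega_p/K_v$ is unramified for every place $v\mid p$;
\item there are twelve odd primes, different from $p$, above which all the ramification indices of $K/\Q$ are even.
\end{enumerate}
Then every finite place of $K$ not above $p$ has infinite residue degree in $K^\ur$.
\end{main}

With $p=2$, this applies to every imaginary biquadratic field in which $2$ is totally ramified and twelve odd primes ramify. It also applies to $\Q(\zeta_m)$ when $m$ is divisible by $8$ and by twelve odd primes.

\subsection{} By \cite[Theorem A]{L1}, any finite set of prime powers is contained in some support. We can prescribe the support exactly, and with a Galois field.

\begin{main}\label{thD}
Let $q_1,\dots,q_s$ be distinct prime powers, with $s\geq0$. There is an infinite Galois extension $\KK/\Q$ with
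$$\Supp(\KK)=\{\C,q_1,\dots,q_s\}$$
if and only if the $q_j$ are pairwise coprime. In that case $\KK$ can be taken unramified over a number field.
\end{main}

\subsection{} An abelian version of the argument gives infinite prime supports, together with some information on Hilbert class field towers.

\begin{main}\label{thE}
Let $k$ be an imaginary quadratic field.
\begin{enumerate}
\item There is an asymptotically good Galois extension $\KK/\Q$ such that $\PSupp(\KK)$ is exactly the set of primes which do not split in $k$.
\item If twelve odd primes ramify in $k$, then every prime which splits in $k$ has infinite residue degree in the Hilbert class field tower of $k$.
\end{enumerate}
\end{main}

\subsection{} Here is the idea behind Theorems \ref{thA}, \ref{thC} and \ref{thD}. Let $F$ run through the layers of a totally real tower of bounded root discriminant in which $p$ splits. Consider the Hilbert modular forms of weight two over $F$ which are Steinberg above $p$. Modulo $p$, their Galois representations become trivial over $\Omega_p$ at these places, so one base change removes the ramification for all $F$ at once. If a Frobenius element had bounded order, the corresponding Hecke operator would satisfy an equation of bounded degree modulo $p$. This is impossible, because that operator is the adjacency operator of a graph containing larger and larger balls of a regular tree. We work with the whole algebra generated by the Galois representations, and so we need no information on their residual images.

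Several ingredients come from elsewhere. Automorphic forms with prescribed local components were used by Chenevier and Clozel \cite{CC} to show that decomposition groups are large at primes where arbitrary ramification is allowed. Demb\'el\'e \cite{De} used Hilbert modular forms modulo $2$ to build a large field with little ramification. Our estimate for short cycles is a variant of the girth estimate of Lubotzky, Phillips and Sarnak \cite{LPS}, and it rests on the fact that totally $p$-adic numbers have height bounded below, for which see Bombieri and Zannier \cite{BZ}. The use of heights to bound from below the order of a split prime in the class group of a CM field is due to Amoroso and Dvornicich \cite{AD}. The towers of \S\ref{basic} are built as in \cite{HMR}.

\medskip

Section \ref{basic} collects three preliminary lemmas. Theorem \ref{thE} is proved in \S\ref{abelian}, which serves as a model for what follows. In \S\ref{forms} we relate residue degrees to Hecke operators, and in \S\ref{trees} we show that these operators satisfy no equation of small degree. The remaining statements are deduced in \S\ref{proofs}.

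\section{Basic facts on infinite Galois number fields}\label{basic}

We say that a Galois extension of $\Q$ has \emph{finite inertia} if only finitely many primes ramify in it and their inertia groups are finite. A compositum of two such extensions has finite inertia, since its inertia groups embed in the products of those of the factors.

\begin{lemme}\label{invariants}
Let $\KK/\Q$ be an infinite Galois extension with finite inertia. Then $\KK$ is unramified over a finite Galois subextension $K$, and $\phi_\infty=2/\log\rd_K>0$. If a prime $\ell$ has ramification index $e$ and residue degree $f\leq\infty$ in $\KK$, then $\phi_{\ell^m}=\phi_\infty/(ef)$ for $m=f$, and $\phi_{\ell^m}=0$ for $m\neq f$.
\end{lemme}

\begin{proof}
Choose one inertia group above each ramified place of $\Q$, the real place included. Some open normal subgroup of $\Gal(\KK/\Q)$ meets these finitely many finite groups trivially. Let $K$ be its fixed field. Then $\KK/K$ is unramified, and $K\neq\Q$ by Minkowski's theorem. Write $\KK=\bigcup K_i$ with $K_i\supset K$ Galois over $\Q$. We have $g_{K_i}=\frac12n_{K_i}\log\rd_K$. Above $\ell$ there are $n_{K_i}/(ef_i)$ places of $K_i$, all of norm $\ell^{f_i}$, and $f_i$ increases to $f$.
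\end{proof}

For a pro-$p$ group $G$, let $d(G)$ and $r(G)$ be its generator and relation ranks. The Golod--Shafarevich theorem states that $G\neq1$ is infinite if $r(G)\leq d(G)^2/4$. More generally, $G$ is infinite if it has a minimal presentation whose relations have Zassenhaus depths at least $a_1,a_2,\dots$, with $1-d(G)\theta+\sum_j\theta^{a_j}<0$ for some $\theta\in(0,1)$; see \cite[\S1]{HMR}.

\begin{lemme}\label{towers}\leavevmode
\begin{enumerate}
\item Let $T$ be a finite set of primes, and $S$ a set of $t$ odd primes disjoint from $T$. Suppose that $t$ is large enough in terms of $\#T$; for $\#T=1$, the value $t=12$ suffices. Then there is an infinite totally real pro-$2$ extension of $\Q$, unramified outside $S$ and with inertia groups of order at most $2$, in which the primes of $T$ split completely.
\item For every prime $p$ there is an infinite pro-$3$ extension of $\Q$ with finite inertia in which $p$ splits completely and all the decomposition groups are finite.
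\end{enumerate}
\end{lemme}

\begin{proof}
(1) The Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $S\cup\{\infty\}$ has generator rank $t$ and relation rank at most $t+1$ \cite[Chapter 11]{Ko}. Let $G$ be its quotient by the following $t+1+\#T$ relations: the square of a generator of inertia at each prime of $S$, a complex conjugation, and a Frobenius at each prime of $T$. Then
$$d(G)\geq t-1-\#T,\qquad r(G)-d(G)\leq t+2+\#T.$$
Hence $r(G)\leq d(G)^2/4$ for large $t$. For $t=12$ and $\#T=1$ we have $d(G)\geq10$, so that $d(G)^2/4-d(G)\geq15$, as required.

(2) Take $t$ primes congruent to $1$ modulo $3$ and different from $p$. Let $G$ be the Galois group of the maximal pro-$3$ extension unramified outside them and split at $p$. In the same way $d(G)\geq t-1$ and $r(G)\leq d(G)+2$. For large $t$ there is therefore a $\theta\in(0,1)$ with $1-d(G)\theta+r(G)\theta^2<0$. Let $x_1,x_2,\dots$ be a list of elements of $G$ consisting of a Frobenius lift and a generator of inertia at one place above each prime. Add the relations $x_j^{3^{b_j}}$, with $b_j\geq1$. They have depth at least $3^{b_j}$, so the quotient is infinite if the $b_j$ are large enough. Its decomposition groups are finite.
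\end{proof}

The splitting of $p$ in these towers will be combined with the following form of the product formula.

\begin{lemme}\label{product}
Let $L$ be a number field, $p$ a prime and $v\nmid p$ a finite place of $L$. Let $z\in L^\times$ be integral at all finite places other than $v$, divisible by $p^4$ at all places above $p$, and of absolute value at most $4$ in every complex embedding. If $\ord_v z\geq-a$, then $\N v^{\,a}\geq4^{n_L}$.
\end{lemme}

\begin{proof}
We have $4^{n_L}\geq|\N_{L/\Q}\,z|\geq p^{4n_L}\N v^{-a}\geq16^{n_L}\N v^{-a}$.
\end{proof}

\section{On class groups in towers of CM fields}\label{abelian}

\subsection{} Let $k$ be an imaginary quadratic field. Fix a prime $p$ which is inert in $k$, and let $h$ be the order of $(\OO_k/p^2\OO_k)^\times$. Let $F$ be a totally real Galois number field in which $p$ splits completely, and put $L=kF$. Complex conjugation $c$ is central in $\Gal(L/\Q)$. Let $H_F$ be the unramified abelian extension of $L$ whose group is the class group of $L$ modulo the classes fixed by $c$. It is Galois over $\Q$.

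\begin{prop}\label{CM}
Every prime of $L$ fixed by $c$ splits completely in $H_F$. If $\ell$ splits in $k$, every prime of $H_F$ above $\ell$ has norm at least $2^{n_F/h}$.
\end{prop}

\begin{proof}
The first assertion follows from the definition of $H_F$. For the second, let $\Lg$ be a prime of $L$ above $\ell$, so that $\Lg\neq\bar\Lg$, and let $m$ be its residue degree in $H_F$. The class of $\Lg^m$ is fixed by $c$, so $(\Lg/\bar\Lg)^m=(\gamma)$ for some $\gamma\in L^\times$. The element $u=\gamma/\bar\gamma$ generates $(\Lg/\bar\Lg)^{2m}$, and is therefore not a root of unity. All its conjugates have absolute value $1$. Since $\OO_L/p^2\OO_L$ is a product of copies of $\OO_k/p^2\OO_k$, we have $u^h\equiv1\pmod{p^2}$. Lemma \ref{product}, applied to $z=(u^h-1)^2$ at the place $\bar\Lg$, gives $\N\Lg^{4mh}\geq4^{2n_F}$. This says that $\N\Lg^m\geq2^{n_F/h}$.
\end{proof}

\subsection{Proof of Theorem \ref{thE}}
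(1) Let $\FF=\bigcup F_i$ be the field of Lemma \ref{towers}(2), with $F_i/\Q$ finite and Galois. The $F_i$ have odd degree, so they are totally real. Let $\KK$ be the compositum of the $H_{F_i}$. It is Galois over $\Q$ and unramified over $k\FF$, so it has finite inertia. By Proposition \ref{CM}, a prime which splits in $k$ has infinite residue degree in $\KK$.

Suppose that $\ell$ does not split in $k$. Its decomposition groups in $\Gal(kF_i/\Q)$ have even order, so they contain the unique involution $c$. The primes above $\ell$ therefore split completely in $H_{F_i}/kF_i$. Hence $\ell$ has the same residue degree in $\KK$ as in $k\FF$, and this degree is finite. We conclude by Lemma \ref{invariants}.

(2) Take instead the field $\FF=\bigcup F_i$ of Lemma \ref{towers}(1), with $T=\{p\}$ and $S$ a set of twelve odd primes ramified in $k$. By Abhyankar's lemma $k\FF/k$ is unramified. Each $H_{F_i}$ is thus an unramified solvable extension of $k$, and Proposition \ref{CM} gives the result. \qed

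\medskip

This argument says nothing about a prime whose decomposition group contains $c$, and in any Galois CM field such primes have positive density. To reach them we replace the CM extension of $F$ by a totally definite quaternion algebra, which splits at all but finitely many places.

\section{On fields cut out by quaternionic forms}\label{forms}

\subsection{Local data} This subsection is needed only for Theorem \ref{thD}. For Theorems \ref{thA} and \ref{thC}, the set $\Sigma$ below is empty, and the character $\omega$ and the representation $\sigma$ are trivial. We write $G_L$ for the absolute Galois group of a field $L$.

For each prime $\ell$ we fix an irreducible representation $\tau_\ell:G_{\Q_\ell}\to\GL_2(\C)$ which factors through a finite totally ramified extension.

If $\ell$ is odd, let $\psi$ be a non-trivial character of the group
$$\Q_\ell(\sqrt\ell)^\times\big/\langle\sqrt\ell\rangle\,\mu_{\ell-1}\big(1+\ell\,\mathbb{Z}_\ell[\sqrt\ell]\big)\simeq\mathbb{F}_\ell,$$
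and let $\tau_\ell$ be the induced representation. The conjugate of $\psi$ is $\psi^{-1}\neq\psi$, so $\tau_\ell$ is irreducible. It cuts out a totally ramified extension because $\psi$ is trivial on a uniformizer. As $\psi$ is trivial on $\Q_\ell^\times$, the determinant of $\tau_\ell$ is the character of $\Q_\ell(\sqrt\ell)$.

If $\ell=2$, let $\tau_2$ be the two-dimensional representation of the totally ramified dihedral extension $\Q_2(\sqrt{-1},\sqrt[4]2)$ of degree $8$. Its determinant is the character of $\Q_2(\sqrt{-1})$.

In both cases, let $\Lambda_\ell$ be the fixed field of the subgroup on which $\tau_\ell$ is scalar. It is a finite totally ramified Galois extension of $\Q_\ell$.

Let $\Sigma$ be a finite set of primes. We call it \emph{even} if an even number of its elements are not congruent to $1$ modulo $4$. Put $2^*=-4$, and $\ell^*=(-1)^{(\ell-1)/2}\ell$ for odd $\ell$. Let $\omega$ be the idele class character of $\Q$, of order at most $2$, attached to the discriminant $\prod_{\ell\in\Sigma}\ell^*$. It is unramified outside $\Sigma$, and it is trivial at infinity when $\Sigma$ is even. For $\ell\in\Sigma$, its component $\omega_\ell$ agrees with $\det\tau_\ell$ on the units. After an unramified twist of finite order, which does not change $\Lambda_\ell$, we may assume that $\det\tau_\ell=\omega_\ell$.

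Let $D_\ell$ be the quaternion division algebra over $\Q_\ell$. For $\ell\in\Sigma$, let $\sigma_\ell$ be the representation of $D_\ell^\times$ whose contragredient corresponds to $\tau_\ell$ under the local Langlands and Jacquet--Langlands correspondences \cite{BH}. It is irreducible, of dimension greater than $1$, with central character $\omega_\ell$ and finite image.

\subsection{The Hecke module}\label{setting} From here to Proposition \ref{key} we fix an even set $\Sigma$ and a prime $p\notin\Sigma$ with $\omega_p=1$. Let $\sigma_p$ be the trivial representation of $D_p^\times$. We also fix an isomorphism $\C\simeq\overline{\Q}_p$.

A number field $F$ is called \emph{admissible} if it is totally real, of even degree, and the primes of $\Sigma\cup\{p\}$ split completely in it. For such a field, let $R$ be the set of places above $\Sigma\cup\{p\}$, and let $B$ be the quaternion algebra over $F$ ramified exactly at $R$ and at the real places. It exists because $n_F$ is even. For $w\in R$ above $\ell$, we identify $B_w$ with $D_\ell$ and put $\sigma_w=\sigma_\ell$. For finite $w\notin R$, we identify $B_w$ with $M_2(F_w)$ so that a fixed maximal order of $B$ has completion $M_2(\OO_w)$. Hats denote finite adeles. Put
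$$U=\big\{u\in\hat B^\times:\ u_w\in F_w^\times\GL_2(\OO_w)\text{ for all }w\notin R\big\}.$$

Let $\omega_F=\omega\circ\N_{F/\Q}$. The representation $\bigotimes_{w\in R}\sigma_w$ extends to a representation $\sigma$ of $U$ in which $\prod_{w\notin R}\GL_2(\OO_w)$ acts trivially and $\hat F^\times$ acts through $\omega_F$. It has finite image. It is trivial on $F^\times$, because $\omega_F$ is trivial at infinity.

Let $\OO$ be the ring of integers of a large enough finite extension of $\Q_p$, which may depend on $F$. Let $\varpi$ be a uniformizer and $\kappa=\OO/\varpi$. Choose a $U$-stable $\OO$-lattice $W$ in $\sigma$, and put
$$M=\big\{f:B^\times\backslash\hat B^\times\to W\ :\ f(gu)=\sigma(u)^{-1}f(g)\text{ for all }u\in U\big\}.$$
This is a free $\OO$-module of finite rank. For a finite place $v\notin R$, the Hecke operator is $(T_vf)(g)=\sum_jf(g\beta_j)$. Here the $\N v+1$ elements $\beta_j$ represent, modulo right multiplication by $\GL_2(\OO_v)$, the matrices in $M_2(\OO_v)$ whose determinant is a uniformizer.

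The space $M\otimes_\OO\overline{\Q}_p$ is a direct sum of simultaneous eigenspaces for the $T_v$, indexed by automorphic representations of $B^\times$. One-dimensional representations can occur only if $\Sigma=\emptyset$. They are then of the form $\chi\circ\Nrd$ with $\chi^2=1$, and $T_v$ acts on them by $\pm(\N v+1)$. Let $\Pi$ be the finite set of the other representations which occur, and let $a_v(\pi)$ be the eigenvalue of $T_v$ on $\pi\in\Pi$.

By \cite{JL}, each $\pi\in\Pi$ corresponds to a Hilbert cusp form of parallel weight $2$ and character $\omega_F$. This form is unramified outside $R$, is Steinberg above $p$, and has parameter $\tau_\ell$ above $\ell\in\Sigma$. We need the following known properties of its Galois representation, in which $\epsilon$ is the $p$-adic cyclotomic character. The existence and parts (1) and (2) are in Carayol \cite{Ca} and Taylor \cite{Ta}. For part (3), see Wiles \cite[Theorem 2]{Wi} or Saito \cite{Sa}.

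\begin{theo}\label{galois}
For each $\pi\in\Pi$ there is a continuous representation $\rho_\pi:G_F\to\GL_2(\overline{\Q}_p)$ of determinant $\omega_F\epsilon$ such that:
\begin{enumerate}
\item $\rho_\pi$ is unramified at every finite place $v\notin R$, and $\tr\rho_\pi(\Frob_v)=a_v(\pi)$;
\item for $w$ above $\ell\in\Sigma$, the restriction of $\rho_\pi$ to $G_{F_w}=G_{\Q_\ell}$ is the twist of $\tau_\ell$ by a character which does not depend on $\pi$;
\item for $w\mid p$, the restriction of $\rho_\pi$ to $G_{F_w}=G_{\Q_p}$ is conjugate to $\left(\begin{smallmatrix}\epsilon&*\\0&1\end{smallmatrix}\right)$.
\end{enumerate}
\end{theo}

After enlarging $\OO$ and conjugating, we assume that every $\rho_\pi$ takes its values in $\GL_2(\OO)$.

\subsection{Residue degrees and Hecke operators}

\begin{prop}\label{field}
Every admissible field $F$ has a finite Galois extension $F'$ with the following properties.
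\begin{enumerate}
\item $F'/F$ is unramified at the finite places outside $R$.
\item The completions of $F'$ above $p$ lie in $\Omega_p$, and those above $\ell\in\Sigma$ lie in $\Lambda_\ell$.
\item If a finite place $v\notin R$ has residue degree $m$ in $F'/F$, there is a monic polynomial $P\in\OO[X]$ of degree $2m+2$ such that $P(T_v)M\subset\varpi M$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\Pi$ is empty, then $T_v^2-(\N v+1)^2$ kills $M$ and we take $F'=F$. Otherwise put $\rho=(\rho_\pi)_{\pi\in\Pi}$, and let $\A$ be the $\OO$-span of $\rho(G_F)$ in $\prod_\Pi M_2(\OO)$. It is an $\OO$-algebra, and $\bar\A=\A/\varpi\A$ is a finite $\kappa$-algebra. The elements of $G_F$ whose image in $\bar\A$ lies in $\kappa^\times$ form an open normal subgroup. Let $F'$ be its fixed field. Property (1) follows from Theorem \ref{galois}(1).

Let $w$ lie above $\ell\in\Sigma$. By Theorem \ref{galois}(2), an element of $G_{\Lambda_\ell}\subset G_{F_w}$ acts in all the $\rho_\pi$ by one and the same scalar, so it fixes $F'$. Now let $w\mid p$. By Theorem \ref{galois}(3),
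$$\big(\rho(g)-\epsilon(g)\big)\big(\rho(g')-1\big)=0\qquad(g,g'\in G_{F_w}).$$
Hence $\xi(g)=\rho(g)-1$ satisfies $\xi(gg')=\xi(g)+\epsilon(g)\xi(g')$ in $\A$. In an $\mathbb{F}_p$-basis of $\bar\A$, each coordinate of $\xi$ is thus a continuous cocycle of $G_{\Q_p}$ with values in $\mu_p$. By Hilbert's Theorem 90 it has the form $g\mapsto g(\alpha)/\alpha$ with $\alpha^p\in\Q_p^\times$, so it is trivial on $G_{\Omega_p}$. This proves (2).

For (3), let $\T\subset\prod_\Pi\OO$ be the $\OO$-algebra generated by the elements $t_w=(a_w(\pi))_\pi$, for $w\notin R$. It is closed, so the Chebotarev density theorem gives $\tr\rho(g)\in\T$ for all $g\in G_F$. Also $\det\rho(g)\in\OO$. For $x_i\in\rho(G_F)$ and $c_i\in\OO$ we have
$$\det\Big(\sum_ic_ix_i\Big)=\sum_ic_i^2\det x_i+\sum_{i<j}c_ic_j\big(\tr x_i\tr x_j-\tr(x_ix_j)\big).$$
It follows that $\det(\A)\subset\T$.

Let $x=\rho(\Frob_v)$. By the Cayley--Hamilton theorem, the tuple of scalar matrices $t_v$ equals $x+(\det x)x^{-1}$, and so it belongs to $\A$. The image $\bar x$ of $x$ in $\bar\A$ satisfies $\bar x^m\in\kappa^\times$. The algebra $\kappa[\bar x]$ therefore has dimension at most $m$ and contains $\bar x^{-1}$, hence also the image of $t_v$. Consequently there are a monic polynomial $P_0\in\OO[X]$ of degree $m$ and an element $a\in\A$ with $P_0(t_v)=\varpi a$. Taking determinants, we find
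$$P_0(t_v)^2=\varpi^2\det a\in\varpi\T.$$
So there is a polynomial $H$ in the Hecke operators, with coefficients in $\OO$, such that $P_0(T_v)^2-\varpi H$ vanishes on the eigenspaces indexed by $\Pi$. Then
$$\big(T_v^2-(\N v+1)^2\big)\big(P_0(T_v)^2-\varpi H\big)=0$$
on all of $M$, and we take $P=(X^2-(\N v+1)^2)P_0^2$.
\end{proof}

\section{On Hecke operators and trees}\label{trees}

We keep the notation of \S\ref{setting}. Our aim is the following statement, in which the index $i$ marks the objects attached to $F_i$.

\begin{prop}\label{noequation}
Let $F_i$ be admissible fields whose degrees tend to infinity. For each $i$ let $v_i\notin R_i$ be a finite place of $F_i$, and suppose that the completions at the $v_i$ are all isomorphic to one local field $J$. Let $m\geq1$. Then for infinitely many $i$ there is no monic polynomial $P\in\OO_i[X]$ of degree at most $m$ with $P(T_{v_i})M_i\subset\varpi_iM_i$.
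\end{prop}

\subsection{} Let $F$ be admissible and let $v\notin R$ be a finite place. The group $\PGL_2(F_v)$ acts on its Bruhat--Tits tree. We write $\operatorname{dist}$ for the distance in the tree, $x_0$ for the vertex fixed by $\GL_2(\OO_v)$, and $|\gamma|=\operatorname{dist}(x_0,\gamma x_0)$. Put
$$\Gamma=\big\{\gamma\in B^\times:\ \gamma\in F_w^\times\GL_2(\OO_w)\text{ for all finite }w\notin R\cup\{v\}\big\}\big/F^\times.$$
We regard $\Gamma$ as a subgroup of $\PGL_2(F_v)$. Let $\OO_D$ be the maximal order of $D_p$, and let $h$ be the order of the finite group
$$\Delta=D_p^\times/\Q_p^\times(1+p^2\OO_D).$$
The number $h$ depends only on $p$.

\begin{lemme}\label{count}
If $r\geq0$ and $\N v^{2hr}<4^{n_F}$, then at most $h$ elements $\gamma\in\Gamma$ satisfy $|\gamma|\leq r$.
\end{lemme}

\begin{proof}
For $\beta\in\Gamma$, put
$$z(\beta)=\frac{\Nrd(\beta-\bar\beta)}{\Nrd\beta}=4-\frac{(\Trd\beta)^2}{\Nrd\beta}\in F.$$
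This does not depend on the representative of $\beta$ in $B^\times$, and it vanishes only for $\beta=1$. At each place it can be computed after multiplying $\beta$ by a local scalar. It has the following properties.
\begin{itemize}
\item At the real places $0\leq z(\beta)\leq4$, because $B$ is definite.
\item At a finite place $w\neq v$, it is integral. For $w\notin R$ this comes from the definition of $\Gamma$. For $w\in R$ it holds because $\ord_w\circ\Nrd$ is a valuation on $B_w$.
\item At $v$, we can scale $\beta$ to an integral matrix whose determinant has valuation $|\beta|$. Hence $\ord_vz(\beta)\geq-|\beta|$.
\item If $w\mid p$ and the image of $\beta$ under $B_w^\times\to\Delta$ is trivial, then $p^4$ divides $z(\beta)$ at $w$.
\end{itemize}

Fix a place $w_0\mid p$. Let $\gamma_1,\gamma_2\in\Gamma$ satisfy $|\gamma_1|,|\gamma_2|\leq r$ and have the same image in $\Delta$ at $w_0$. It suffices to show that $\gamma=\gamma_1^{-1}\gamma_2$ is trivial. The element $\gamma^h$ has trivial image in $\Delta$ at every place above $p$, and $|\gamma^h|\leq2hr$. If $\gamma^h\neq1$, Lemma \ref{product} applied to $z(\gamma^h)$ gives $\N v^{2hr}\geq4^{n_F}$, contrary to our assumption.

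So $\gamma^h=1$ in $\Gamma$, and $u=\gamma\bar\gamma^{-1}\in B^\times$ satisfies $u^h=1$. At $w_0$, the element $u$ lies in the torsion-free group $1+p^2\OO_D$. Therefore $u=1$, and $\gamma=1$ in $\Gamma$.
\end{proof}

The group $\Gamma$ may have torsion, so we have to move away from $x_0$ to find a ball which embeds in the quotient.

\begin{lemme}\label{vertex}
In the situation of Proposition \ref{noequation}, there is a vertex $x$ of the tree of $\PGL_2(J)$ such that, for infinitely many $i$,
$$\operatorname{dist}(x,\gamma x)>2m\quad\text{for all }\gamma\in\Gamma_i\setminus\{1\}.$$
\end{lemme}

\begin{proof}
The norm of $v_i$ is constant. By Lemma \ref{count} there are numbers $r_i\geq0$, tending to infinity, such that fewer than $h$ non-trivial elements of $\Gamma_i$ satisfy $|\gamma|\leq r_i$. Call them $\gamma_{i,1},\dots,\gamma_{i,s}$. Passing to a subsequence, we may assume that $s$ does not depend on $i$. The sets $\{\gamma:|\gamma|\leq r\}$ are compact in $\PGL_2(J)$. So we may also assume, for each $j$, that either $|\gamma_{i,j}|\to\infty$ or $\gamma_{i,j}$ converges to some $\delta_j\in\PGL_2(J)$.

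As $J$ has characteristic zero, $\PGL_2(J)$ has an open torsion-free subgroup $V$ fixing $x_0$. The group $\Gamma_i\cap V$ has at most $h$ elements, so it is trivial. Hence none of the $\delta_j$ equals $1$, and each of them fixes at most two points of $\mathbb{P}^1(J)$, the set of ends of the tree. Choose an end fixed by none of the $\delta_j$. As $x$ tends to this end along a ray, all the distances $\operatorname{dist}(x,\delta_jx)$ tend to infinity. Fix an $x$ for which they all exceed $2m$.

Let $i$ be large. For the convergent sequences we have $\gamma_{i,j}x=\delta_jx$. Every other $\gamma\in\Gamma_i\setminus\{1\}$ satisfies
$$\operatorname{dist}(x,\gamma x)\geq|\gamma|-2\operatorname{dist}(x_0,x)>2m.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{noequation}}
Take $x$ and $i$ as in Lemma \ref{vertex}, and drop the index $i$. We view $\GL_2(F_v)$ inside $\hat B^\times$. Two of its elements $g,g'$ lie in the same double coset modulo $B^\times$ and $U$ if and only if $g'x_0\in\Gamma gx_0$.

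Choose $g\in\GL_2(F_v)$ with $gx_0=x$, and choose $e\in W\setminus\varpi W$. If $bg=gu$ with $b\in B^\times$ and $u\in U$, then $b$ defines an element of $\Gamma$ fixing $x$. So $b\in F^\times$, $u=b$ and $\sigma(u)=1$. We can therefore define $f\in M$ by
$$f(bgu)=\sigma(u)^{-1}e\quad(b\in B^\times,\ u\in U),\qquad f=0\text{ outside }B^\times gU.$$
For $g'\in\GL_2(F_v)$, we have $f(g')=0$ if $g'x_0\notin\Gamma x$, and $f(g')\notin\varpi W$ if $g'x_0=x$.

Let $P$ be monic of degree $a\leq m$. Take $g_1\in\GL_2(F_v)$ such that $y=g_1x_0$ is at distance $a$ from $x$. For $j\leq a$, the value $(T_v^jf)(g_1)$ is a sum over the walks of length $j$ starting at $y$. Each walk contributes a term $f(g')$, where $g'x_0$ is its endpoint. This endpoint is within distance $2m$ of $x$, so it belongs to $\Gamma x$ only if it equals $x$. That happens for no walk when $j<a$, and for exactly one walk when $j=a$. Thus $(P(T_v)f)(g_1)\notin\varpi W$, and $P(T_v)f\notin\varpi M$. \qed

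\section{Proof of Theorems \ref{thA}, \ref{thC} and \ref{thD}}\label{proofs}

\subsection{} The three theorems are consequences of the next result.

\begin{prop}\label{key}
Let $\Sigma$ and $p$ be as in \S\ref{setting}. Let $S$ be a set of primes satisfying the hypotheses of Lemma \ref{towers}(1) for $T=\Sigma\cup\{p\}$. There is an infinite Galois extension $\MM/\Q$ with the following properties.
\begin{enumerate}
\item It is unramified at the primes outside $S\cup\Sigma\cup\{p\}$, and its inertia groups above $S$ have order at most $2$.
\item Its completions lie in $\Omega_p$ above $p$, and in $\Lambda_\ell$ above $\ell\in\Sigma$.
\item Every prime outside $\Sigma\cup\{p\}$ has infinite residue degree in $\MM$.
\end{enumerate}
In particular $\MM$ has finite inertia.
\end{prop}

\begin{proof}
Let $\FF=\bigcup F_i$ be the field of Lemma \ref{towers}(1), where the $F_i\neq\Q$ are finite and Galois over $\Q$. Each $F_i$ is admissible. Let $\MM$ be the compositum of all the conjugates over $\Q$ of the fields $F_i'$ of Proposition \ref{field}. Since $F_i$ is Galois over $\Q$, these conjugates also have properties (1) and (2) of that proposition. This gives (1) and (2).

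Suppose that a prime $\ell\notin\Sigma\cup\{p\}$ has finite residue degree $f$ in $\MM$. Its ramification index is at most $2$, so the completion $J$ of $\FF$ at a place above $\ell$ is a finite extension of $\Q_\ell$. Let $v_i$ be the restriction of this place to $F_i$. For all large $i$, the completion of $F_i$ at $v_i$ is $J$. The residue degree of $v_i$ in $F_i'/F_i$ is at most $f$. By Proposition \ref{field}(3), for every $i$ some monic polynomial in $T_{v_i}$ of degree at most $2f+2$ maps $M_i$ into $\varpi_iM_i$. This contradicts Proposition \ref{noequation}.
\end{proof}

\subsection{Proof of Theorem \ref{thC}}
Apply Proposition \ref{key} with $\Sigma=\emptyset$, taking for $S$ the twelve given primes. The extension $K\MM/K$ is unramified above $p$ by hypothesis (1), and above $S$ by hypothesis (2) and Abhyankar's lemma. It is unramified at the other finite places because $\MM/\Q$ is, and $K$ has no real place. Hence $\MM\subset K^\ur$, and Proposition \ref{key}(3) gives the result. \qed

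\subsection{Proof of Theorem \ref{thA} and Corollary \ref{corB}}
The field $\Omega_2=\Q_2(\sqrt{-1},\sqrt2,\sqrt5)$ is unramified over $\Q_2(\zeta_8)$. The group $\Q_3^\times/\Q_3^{\times3}$ is generated by $2$ and $3$, so $\Omega_3=\Q_3(\zeta_3,\sqrt[3]2,\sqrt[3]3)$. All the ramification indices of $K$ above the prime factors of $d$ are even. Theorem \ref{thC} therefore applies to $K$ both for $p=2$ and for $p=3$. These two cases together cover all the finite places, which proves Theorem \ref{thA}.

It follows that, for every $q$, some finite subextension of $K^\ur/K$ has no place of norm at most $q$. So $\phi_q=0$. Every finite subextension $L$ is totally imaginary, with $g_L=\frac12n_L\log\rd_K$, and this gives $\phi_\R$ and $\phi_\C$. Finally, the generalized Brauer--Siegel theorem of \cite{TV}, which is unconditional for asymptotically good towers of Galois fields, states that
$$\lim_i\frac{\log(h_{K_i}R_{K_i})}{g_{K_i}}=1+\sum_q\phi_q\log\frac q{q-1}-\phi_\R\log2-\phi_\C\log2\pi,$$
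the sum being over prime powers. This completes the proof of Corollary \ref{corB}. \qed

\subsection{Proof of Theorem \ref{thD}}
In a Galois number field all the places above a given prime have the same norm. The support of an infinite Galois number field therefore contains at most one power of each prime, and the condition is necessary.

Conversely, write $q_j=\ell_j^{f_j}$ with distinct primes $\ell_j$, and let $\Sigma_0=\{\ell_1,\dots,\ell_s\}$. If $\Sigma_0$ is even, put $\Sigma_1=\Sigma_2=\Sigma_0$. Otherwise choose two new primes congruent to $3$ modulo $4$, and form $\Sigma_1$ by adding the first to $\Sigma_0$ and $\Sigma_2$ by adding the second. Choose distinct primes $p_1,p_2\notin\Sigma_1\cup\Sigma_2$ such that the character $\omega$ attached to $\Sigma_i$ is trivial at $p_i$. Then
$$(\Sigma_1\cup\{p_1\})\cap(\Sigma_2\cup\{p_2\})=\Sigma_0.$$
Let $\MM_i$ be a field given by Proposition \ref{key} for $\Sigma_i$ and $p_i$.

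Any finite family of local characters of finite order, at distinct places, comes from an idele class character of finite order \cite[Chapter X, Theorem 5]{AT}. So there is an imaginary abelian number field $k$ whose completion at $\ell_j$ is the unramified extension of $\Q_{\ell_j}$ of degree $f_j$, for every $j$.

Put $\KK=k\MM_1\MM_2$. This field is totally imaginary and Galois over $\Q$, and it has finite inertia. A prime outside $\Sigma_0$ has infinite residue degree in $\MM_1$ or in $\MM_2$, hence in $\KK$. The completion of $\KK$ at $\ell_j$ contains that of $k$, and it lies in the compositum of the latter with the totally ramified field $\Lambda_{\ell_j}$. Its residue degree is thus exactly $f_j$. By Lemma \ref{invariants}, $\KK$ is unramified over a number field and $\Supp(\KK)=\{\C,q_1,\dots,q_s\}$. \qed

\medskip

We end with what the method leaves open. It gives no control on complex conjugation, so it does not prove the totally real analogue of Theorem \ref{thD}. The extensions $F'/F$ need not be solvable, so it does not decide whether Theorem \ref{thA} holds for Hilbert class field towers or for $p$-class field towers. Nor does it tell us which primes divide the order of a Frobenius element. In particular, we do not know whether the residue fields of $K^\ur$ can be algebraically closed.

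\end{document}
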